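\documentclass[a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mink}{\mathbb{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\title{The Plateau problem for acausal Jordan curves\\ in Minkowski $4$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every acausal Jordan curve in Minkowski $4$-space bounds an immersed spacelike disk with zero mean curvature vector. No smoothness, convexity or smallness is assumed, and the disk has neither branch points nor lightlike points in its interior. As in Garnier's scheme, which Desideri brought to Minkowski $3$-space, polygons are treated first, and the only unknowns are the pre-images of their vertices. Our polygons have lightlike edges, so that the isomonodromic family is explicit and the solutions are the critical points of its tau function. Singular points are removed by deforming the polygon in two additional time directions. The classical existence theorems require a definite normal bundle, whereas here it is Lorentzian.
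\end{abstract}

\section*{Introduction}

Let $\Mink^4$ be the space $\R^4$ with the metric $\dd X_1^2+\dd X_2^2+\dd X_3^2-\dd X_4^2$. A spacelike surface in $\Mink^4$ is called \emph{stationary}, or \emph{extremal}, when its mean curvature vector vanishes. The minimal surfaces of $\R^3$ and the maximal surfaces of $\Mink^3$ are examples. The normal planes are Lorentzian, so small bumps increase the area in some normal directions and decrease it in others: a stationary surface is always a saddle point of the area. These surfaces were studied by Al\'ias and Palmer~\cite{AP}, Palmer~\cite{Palmer}, and Liu, Ma, Wang and Wang~\cite{LMWW}. Their analogues in curved spacetimes are central in holography~\cite{HRT,Wall}.

The Plateau problem is well understood when the normal bundle is definite. In $\R^3$, every Jordan curve bounds a minimal disk, by Douglas~\cite{Douglas} (and Rad\'o~\cite{Rado} for rectifiable curves). Osserman~\cite{Osserman}, Gulliver~\cite{Gulliver} and Alt~\cite{Alt} proved that disks of least area have no interior branch point. For maximal hypersurfaces we have the theorems of Bartnik and Simon~\cite{BS} and Quien~\cite{Quien}; see also Ye and Ma~\cite{YM}. Maximal submanifolds of higher codimension, whose normal directions are all timelike, were constructed by Li~\cite{Li} and by Labourie, Toulisse and Wolf~\cite{LTW}. In a four-dimensional spacetime, Eichmair's solution of the Plateau problem for marginally trapped surfaces~\cite{Eichmair} makes one of the two components of the mean curvature vanish. We know of no theorem in the literature that makes both vanish for a general curve in $\Mink^4$.

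Garnier's approach~\cite{Garnier}, completed by Desideri~\cite{De1}, does not minimize area. By Schwarz reflection, a disk bounded by a polygon gives a Fuchsian equation whose monodromy can be read off the polygon. The remaining unknown is the position $t$ of the singularities, which ranges over a simplex. Desideri~\cite{De2} observed that this scheme makes sense in Lorentzian signature, and used it to construct maximal disks with singularities in $\Mink^3$. We work in $\Mink^4$, and we obtain disks without singularities. A curve is \emph{acausal} if any two distinct points of it differ by a spacelike vector.

\begin{thm}\label{thm1}
Every acausal Jordan curve $\Gamma\subset\Mink^4$ bounds an immersed stationary disk. That is, there is a continuous map from the closed unit disk to $\Mink^4$ which sends the circle homeomorphically onto $\Gamma$, and which is a real-analytic spacelike immersion with zero mean curvature vector in the interior.
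\end{thm}

The curve may be non-rectifiable, and its projection to $\R^3$ may be knotted. The word ``acausal'' cannot be replaced by ``smooth and spacelike'' (Remark~\ref{rem-eight}). We make no claim about regularity at the boundary.

The proof works with any number $m\geq0$ of time directions, and it needs this freedom even when $m=1$. Let $\R^{3,m}$ be $\R^3\times\R^m$ with the quadratic form $|X'|^2-|X''|^2$. Write $\C_+=\{z=x+iy,\ y>0\}$ and $\overline\R=\R\cup\{\infty\}$.

\begin{thm}\label{thm2}
Let $\gamma:\R/\Z\to\R^{3,m}$ parametrize an acausal Jordan curve. There is a continuous map $X:\C_+\cup\overline\R\to\R^{3,m}$ such that:
\begin{enumerate}
\item[(i)] on $\overline\R$ we have $X=\gamma\circ\varphi$, where $\varphi:\overline\R\to\R/\Z$ is continuous, weakly monotone and of degree one;
\item[(ii)] on $\C_+$ the map $X$ is a harmonic, conformal, spacelike immersion;
\item[(iii)] the induced metric $\dd s^2$ and its curvature $K$ satisfy $K\dd s^2\geq-|\dd z|^2/y^2$. If $m\leq1$, then $|K|\dd s^2\leq|\dd z|^2/y^2$.
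\end{enumerate}
\end{thm}

For $m=0$ this gives a short proof of the known fact that every Jordan curve in $\R^3$ bounds an immersed minimal disk, with no local study of branch points.

\bigskip

In Section~\ref{sec1} we introduce stationary disks with singularities, and an inequality~\eqref{S} under which a limit of immersed disks is either immersed or totally degenerate. In Section~\ref{sec2} we attach an isomonodromic family of Fuchsian systems to a polygon with lightlike edges. In~\cite{De2}, conformality is built into the family and the edge lengths must be adjusted. Here the edges are built in, and conformality is the equation to be solved. In Section~\ref{sec3} we study the tau function near the boundary of the simplex. It has an interior maximum (whereas~\cite{De2} uses a degree argument), and its second variation there gives~\eqref{S}. Section~\ref{sec4} contains the main step: along a suitable path of polygons in $\R^{3,m+2}$, almost every polygon bounds a disk with no singular point. In Section~\ref{sec5} we pass from polygons to curves.

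\bigskip

Our scheme resembles that of~\cite{De2} but uses none of its results. Several ingredients are known. Our tau function is the Koba--Nielsen factor of string theory, and its critical points solve the scattering equations~\cite{GM,CHY}. Its expression through cross-ratios is standard (see~\cite{ABHY}), and it is a discrete form of Douglas's functional (compare~\cite{MO}). Maximal surfaces with lightlike edges are studied in~\cite{AF}. The deformation of Section~\ref{sec3} is Schiffer's interior variation~\cite{SS}, and \eqref{S} is a curvature estimate of the kind known for stable minimal surfaces~\cite{Schoen}. Lemma~\ref{lem-rado} is a form of Rad\'o's lemma. The use of a value function at almost every parameter is in the spirit of Struwe's monotonicity trick~\cite{Struwe}. The exclusion of jumps in Section~\ref{sec5} follows Douglas~\cite{Douglas}.

\section{Stationary surfaces and generalized stationary disks}\label{sec1}

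\subsection{Stationary surfaces}

We denote by $\ps{\,}{}$ the bilinear form of $\R^{3,m}$ and its complex bilinear extension, and we set $d(p,q)=\ps{p-q}{p-q}$. To a harmonic map $X:\C_+\to\R^{3,m}$ we attach its \emph{Weierstrass data} $\Phi$, which is holomorphic, and a real-analytic function $\Lambda$:
\[
\Phi=-2\pi i\,\frac{\partial X}{\partial z},\qquad \Lambda=\ps{\Phi}{\overline\Phi}.
\]
Then $2\pi^2\ps{\dd X}{\dd X}=\Lambda|\dd z|^2-\Re\big(\ps{\Phi}{\Phi}\dd z^2\big)$.

\begin{defn}
A \emph{generalized stationary disk} is a harmonic map $X:\C_+\to\R^{3,m}$ with $\ps{\Phi}{\Phi}=0$. It is \emph{regular} if $\Lambda>0$ on the whole of $\C_+$.
\end{defn}

A regular disk is a conformal spacelike immersion. Since it is harmonic, its mean curvature vector vanishes.

\begin{rem}
Identify $\Mink^4$ with the Hermitian $2\times2$ matrices, so that $\ps{v}{v}=-\det v$. A null $\Phi$ factors locally as $uv^t$ with two holomorphic spinors $u,v$, and $\Lambda=\frac12|\det(u,\overline v)|^2$. The singular points are thus the solutions of one complex equation in one complex variable. Those where this equation is nondegenerate survive all small perturbations of the spinors, so general position alone cannot remove them.
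\end{rem}

\subsection{Limits of regular disks}

The disks we construct satisfy the inequality
\begin{equation}\label{S}
2y^2\,\big|\ps{\Phi'}{\Phi'}\big|\leq\Lambda\qquad\text{on }\C_+. \tag{$S$}
\end{equation}
When $\ps{\Phi}{\Phi}=0$, the expression $\ps{\Phi'}{\Phi'}\dd z^4$ is a quartic differential. Hence \eqref{S} is preserved when $X$ is composed with an automorphism of $\C_+$.

\begin{lemma}\label{lem-gauss}
Let $X$ be a regular disk in $\R^{3,m}$ satisfying~\eqref{S}. Then $\log(y^2\Lambda)$ is superharmonic, and assertion \emph{(iii)} of Theorem~\ref{thm2} holds.
\end{lemma}

\begin{proof}
Set $\nu=\Phi'-\Lambda^{-1}\ps{\Phi'}{\overline\Phi}\Phi$. Since $\ps{\Phi}{\Phi}=\ps{\Phi'}{\Phi}=0$, the vector $\nu$ is orthogonal to $\Phi$ and $\overline\Phi$, and
\[
\ps{\nu}{\nu}=\ps{\Phi'}{\Phi'},\qquad
\partial_z\partial_{\bar z}\log\Lambda=\frac{\ps{\nu}{\overline\nu}}{\Lambda}.
\]
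The tangent plane is spacelike, so the normal space has signature $(1,m)$. In an orthonormal basis of it, write $\nu=(\nu_0,\nu_1,\dots,\nu_m)$. By the triangle inequality,
\[
\ps{\nu}{\overline\nu}=|\nu_0|^2-\sum_{k\geq1}|\nu_k|^2\leq\Big|\nu_0^2-\sum_{k\geq1}\nu_k^2\Big|=|\ps{\nu}{\nu}|.
\]
If $m\leq1$, the same bound holds for $|\ps{\nu}{\overline\nu}|$. Thus \eqref{S} gives $\partial_z\partial_{\bar z}\log\Lambda\leq1/(2y^2)$, with a two-sided bound if $m\leq1$. We conclude with the identities $\partial_z\partial_{\bar z}\log y^2=-1/(2y^2)$ and $K\dd s^2=-2\,(\partial_z\partial_{\bar z}\log\Lambda)\,|\dd z|^2$.
\end{proof}

\begin{prop}\label{prop-limit}
Let $X_k$ be regular disks in $\R^{3,m}$ which satisfy~\eqref{S} and converge locally uniformly to $X$. Then $X$ is a generalized stationary disk satisfying~\eqref{S}, and either $X$ is regular or $\Lambda\equiv0$.
\end{prop}

\begin{proof}
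The derivatives converge too, which gives the first assertion. Assume $\Lambda\not\equiv0$, and fix $z_0\in\C_+$. By analyticity there is $r\in(0,\Im z_0)$ such that $\Lambda$ does not vanish identically on the circle $|z-z_0|=r$. The functions
\[
F_k(w)=\big\langle\Phi_k(z_0+rw),\overline{\Phi_k(z_0+r/\overline w)}\big\rangle
\]
are holomorphic on a fixed annulus around $|w|=1$. They converge locally uniformly to a function $F\not\equiv0$, and $F_k(w)=\Lambda_k(z_0+rw)$ for $|w|=1$.

Choose a closed annulus $\mathcal A$, with the unit circle in its interior, such that $F$ has no zero on $\partial\mathcal A$. For large $k$, the number of zeros $w_{k,l}$ of $F_k$ in $\mathcal A$ is independent of $k$. Write $F_k=G_k\prod_l(w-w_{k,l})$. There is $c>0$ such that $|G_k|\geq c$ on $\partial\mathcal A$ for large $k$. As $G_k$ has no zero in $\mathcal A$, this bound holds on all of $\mathcal A$. The mean of $\log|w-w_{k,l}|$ over the unit circle is nonnegative. Hence the mean of $\log\Lambda_k$ over $|z-z_0|=r$ is at least $\log c$.

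Since $\log(y^2\Lambda_k)$ is superharmonic, its value at $z_0$ is bounded below independently of $k$. Therefore $\Lambda(z_0)>0$.
\end{proof}

\begin{rem}
Here it is essential that there are only three space directions. In $\R^4=\C^2$, the holomorphic disks $(w^2,w^3+\e w)$, where $w=z-i$ and $\e\neq0$, are regular and satisfy $\ps{\Phi'}{\Phi'}=0$. Their limit as $\e\to0$ has a branch point.
\end{rem}

\subsection{Lightlike polygonal curves}

Let $P$ be a closed polygon with vertices $a_1,\dots,a_N$, where $N=n+3\geq4$. Indices are taken modulo $N$. We write
\[
e_j=a_j-a_{j-1},\qquad d_{ij}=d(a_i,a_j).
\]
A \emph{diagonal} is a pair $\{i,j\}$ of distinct non-consecutive indices.

\begin{defn}
The polygon $P$ is \emph{lightlike} if $\ps{e_j}{e_j}=0$ for every $j$. It is \emph{admissible} if moreover $d_{ij}>0$ for every diagonal.
\end{defn}

\section{Systems associated with a lightlike polygonal curve}\label{sec2}

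\subsection{Reflection and monodromy}

Let $P$ be lightlike, and let $t=(t_1<\dots<t_N)$ be real points. They cut $\overline\R$ into arcs $I_j=(t_j,t_{j+1})$, the arc $I_N$ being the one through $\infty$. The bounded harmonic map with the value $a_j$ on $I_j$, and its Weierstrass data, are
\begin{equation}\label{eq-X}
X_t(z)=a_N-\frac1\pi\sum_{j=1}^Ne_j\arg(z-t_j),\qquad
\Phi(z)=\sum_{j=1}^N\frac{e_j}{z-t_j},
\end{equation}
with $\arg\in(0,\pi)$. As $z$ tends to $t_j$ from all directions, the limits of $X_t$ fill the edge $[a_{j-1},a_j]$. So the arcs correspond to the vertices of $P$, and the points $t_j$ to its edges.

By Schwarz reflection, $X_t$ extends across $I_j$ through the central symmetry at $a_j$. Going once around $t_j$ composes two such symmetries, and translates $X_t$ by $-2e_j$. This monodromy depends on $P$ alone.

For $v\in\R^{3,m}$, set $\iota(v)=\diag(v_1,v_2,v_3,iv_4,\dots,iv_{3+m})$, so that $\tr\iota(v)\iota(w)=\ps{v}{w}$. The Fuchsian system associated with $X_t$ is
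\[
Y'=\sum_{j=1}^N\frac{A_j}{z-t_j}\,Y,\qquad A_j=\iota(e_j).
\]
Its residues commute. They form a constant solution of the Schlesinger system, and the monodromy matrices $\exp(2\pi iA_j)$ do not depend on $t$. The tau function~\cite{JMU} of this isomonodromic family is defined by $\dd\log\tau=\sum_{i<j}\tr(A_iA_j)\,\dd\log(t_i-t_j)$. We work with $W=-\log\tau$, that is,
\begin{equation}\label{eq-W}
W(t)=-\sum_{i<j}\ps{e_i}{e_j}\log|t_i-t_j|.
\end{equation}

\subsection{The conformality condition}

\begin{prop}\label{prop-conf}
The map $X_t$ is a generalized stationary disk if and only if $t$ is a critical point of $W$.
\end{prop}

\begin{proof}
Since the edges are lightlike, $\ps{\Phi}{\Phi}$ has no double pole. Its decomposition in partial fractions is
\[
\ps{\Phi}{\Phi}=2\sum_j\frac1{z-t_j}\sum_{k\neq j}\frac{\ps{e_j}{e_k}}{t_j-t_k}
=-2\sum_j\frac{1}{z-t_j}\,\frac{\partial W}{\partial t_j}.\qedhere
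\]
\end{proof}

\section{Isomonodromic deformations}\label{sec3}

\subsection{Behavior at the boundary of the simplex}

For a diagonal $\{i,j\}$, set
\[
\kappa_{ij}(t)=\int_{I_i}\int_{I_j}\frac{\dd x\,\dd x'}{(x-x')^2}
=\log\left|\frac{(t_i-t_j)(t_{i+1}-t_{j+1})}{(t_{i+1}-t_j)(t_i-t_{j+1})}\right|.
\]
This is positive, and invariant under the automorphisms of $\C_+$.

\begin{lemma}\label{lem-diag}
For every lightlike polygon, $W=\frac12\sum d_{ij}\kappa_{ij}$, where the sum runs over the diagonals.
\end{lemma}

\begin{proof}
Put $\ell_{ij}=\log|t_i-t_j|$ for $i\neq j$, and $\ell_{ii}=0$. We have
\[
2\ps{e_i}{e_j}=d_{i-1,j}+d_{i,j-1}-d_{ij}-d_{i-1,j-1}.
\]
Summation by parts in both indices gives
\[
W=-\frac12\sum_{i,j}\ps{e_i}{e_j}\ell_{ij}
=\frac14\sum_{i,j}d_{ij}\big(\ell_{ij}+\ell_{i+1,j+1}-\ell_{i+1,j}-\ell_{i,j+1}\big).
\]
The coefficient $d_{ij}$ vanishes unless $\{i,j\}$ is a diagonal, and each diagonal occurs twice.
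\end{proof}

Thus $W$ is invariant under the automorphisms of $\C_+$, and each configuration is equivalent to a point of the $n$-dimensional simplex
\[
\pi^n=\{0=t_1<t_2<\dots<t_{N-1}=1,\ t_N=2\}.
\]

\begin{prop}\label{prop-min}
If $P$ is admissible, then $W$ tends to $+\infty$ at the boundary of $\pi^n$. In particular, $W$ attains its minimum over all configurations.
\end{prop}

\begin{proof}
Let $t$ tend to a boundary point of $\pi^n$. Some of the arcs $I_1,\dots,I_{N-2}$ shrink to points, but not all of them, since their lengths add up to $1$. The arcs $I_{N-1}$ and $I_0=I_N$ are fixed. Take a maximal run $I_{i+1},\dots,I_{j-1}$ of shrinking arcs. Then $0\leq i$, $i+2\leq j\leq N-1$ and $(i,j)\neq(0,N-1)$, so $\{i,j\}$ is a diagonal. The limits of $I_i$ and $I_j$ are nondegenerate arcs with a common endpoint, so $\kappa_{ij}\to+\infty$ by Fatou's lemma. All the terms in Lemma~\ref{lem-diag} are positive, hence $W\to+\infty$.
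\end{proof}

\subsection{The second variation}

Fix $z=x+iy\in\C_+$. For small $\e\in\C$ we move the singularities to
\begin{equation}\label{eq-def}
t_j(\e)=t_j-2\,\Re\frac{\e}{z-t_j}.
\end{equation}

\begin{lemma}\label{lem-exp}
For every lightlike polygon and every $t$,
\begin{multline*}
W(t(\e))-W(t)=\Re\big(\e\ps{\Phi}{\Phi}\big)+\frac12\Re\big(\e^2\ps{\Phi'}{\Phi'}\big)\\
+\frac{|\e|^2}{2y^2}\ps{\Im\Phi}{\Im\Phi}+O(|\e|^3),
\end{multline*}
where $\Phi$ and $\Phi'$ are evaluated at $z$.
\end{lemma}

\begin{proof}
Put $\xi_j=1/(z-t_j)$. From $\xi_i-\xi_j=(t_i-t_j)\xi_i\xi_j$ we get
\[
t_i(\e)-t_j(\e)=(t_i-t_j)(1-q_{ij}),\qquad q_{ij}=2\Re(\e\xi_i\xi_j).
\]
Because $\ps{e_j}{e_j}=0$, we may include the terms $i=j$ in the sum:
\begin{align*}
W(t(\e))-W(t)&=-\frac12\sum_{i,j}\ps{e_i}{e_j}\log(1-q_{ij})\\
&=\sum_{i,j}\ps{e_i}{e_j}\Big(\frac{q_{ij}}2+\frac{q_{ij}^2}4\Big)+O(|\e|^3).
\end{align*}
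Now $q_{ij}^2=2\Re(\e^2\xi_i^2\xi_j^2)+2|\e|^2|\xi_i|^2|\xi_j|^2$, and
\[
\sum_j\xi_je_j=\Phi,\qquad\sum_j\xi_j^2e_j=-\Phi',\qquad\sum_j|\xi_j|^2e_j=-\frac{\Im\Phi}{y}.
\]
The formula follows.
\end{proof}

At a critical point we have $\ps{\Phi}{\Phi}=0$, so $\ps{\Im\Phi}{\Im\Phi}=\Lambda/2$. The expansion becomes $W(t(\e))-W(t)=Q_z(\e)+O(|\e|^3)$, with
\begin{equation}\label{eq-Q}
Q_z(\e)=\frac12\Re\big(\e^2\ps{\Phi'}{\Phi'}\big)+\frac{\Lambda}{4y^2}\,|\e|^2 .
\end{equation}

\begin{prop}\label{prop-S}
If $t$ minimizes $W$, then $X_t$ is a generalized stationary disk satisfying~\eqref{S}.
\end{prop}

\begin{proof}
The first assertion is Proposition~\ref{prop-conf}. At a minimum, $Q_z(\e)\geq0$ for all $z$ and $\e$. Choosing the argument of $\e$ so that $\e^2\ps{\Phi'}{\Phi'}\leq0$, we obtain~\eqref{S}.
\end{proof}

So far we only know that $\Lambda\geq0$. By~\eqref{eq-Q}, the trace of the quadratic form $Q_z$ is a positive multiple of $\Lambda(z)$. To exclude singular points, it is therefore enough to make $Q_z$ nonzero for all $z$ at once.

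\section{Polygons that bound regular disks}\label{sec4}

\begin{defn}\label{def-equi}
A closed polygon $b_1,\dots,b_N$ in $\R^{3,m}$, with $N\geq4$ even, is \emph{equilateral with long diagonals} if there is $h>0$ such that $d(b_{j-1},b_j)=h^2$ for every $j$, and $d(b_i,b_j)>h^2$ for every diagonal.
\end{defn}

Fix such a polygon. For $0\leq j\leq N$, set
\[
g_j=\begin{cases}h&\text{if $j$ is odd,}\\0&\text{if $j$ is even,}\end{cases}
\qquad\qquad f_j=h\min(j,N-j).
\]
Both sequences move by $\pm h$ at each step. The first zigzags, while the second rises once and falls once. For $s\in[0,1]$, let $P_s$ be the polygon of $\R^{3,m+2}$ with vertices
\[
a_j(s)=\big(b_j,\ \sqrt{1-s}\;g_j,\ \sqrt s\;f_j\big),
\]
the two new coordinates being timelike. Each $P_s$ is lightlike, since $h^2-(1-s)h^2-sh^2=0$. The polygon $P_0$ is admissible because $|g_i-g_j|\leq h$. By continuity there is $s_0\in(0,1)$ such that $P_s$ is admissible for $0\leq s<s_0$. We denote by $W_s$ the function~\eqref{eq-W} of $P_s$.

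\begin{prop}\label{prop-main}
For almost every $s\in(0,s_0)$, and for every minimum point $t$ of $W_s$, the disk $X_t$ associated with $P_s$ is regular and satisfies~\eqref{S}.
\end{prop}

We need the following lemma.

\begin{lemma}\label{lem-rado}
Let $c_1,\dots,c_N$ be real numbers with sum zero, not all zero. Assume that, for some $k$ with $1\leq k<N$, we have $c_j\geq0$ for $j\leq k$ and $c_j\leq0$ for $j>k$. Then $\psi(z)=\sum_jc_j/(z-t_j)$ has no zero in $\C_+$.
\end{lemma}

\begin{proof}
Choose $x_0\in(t_k,t_{k+1})$. Since $\sum c_j=0$,
\[
(z-x_0)\psi(z)=\sum_j\frac{c_j(t_j-x_0)}{z-t_j}.
\]
The numerators are nonpositive and not all zero. So the imaginary part of the sum is positive on $\C_+$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-main}]
The products $\ps{e_i}{e_j}$ of the edges of $P_s$ are affine in $s$. Hence $W_s=W_0+sV$, where $V=W_1-W_0$.

\smallskip
\emph{Step 1: the first variation of $V$ is never zero.} Fix any $t$, and set
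\[
\psi_f=\sum_j\frac{f_j-f_{j-1}}{z-t_j},\qquad\psi_g=\sum_j\frac{g_j-g_{j-1}}{z-t_j}.
\]
Lemma~\ref{lem-exp} does not require admissibility, so we can apply it to $P_1$ and $P_0$ and subtract. This gives
\begin{equation}\label{eq-V}
V(t(\e))-V(t)=\Re\big(\e\,\mu(z)\big)+O(|\e|^2),\qquad\mu=\psi_g^2-\psi_f^2.
\end{equation}
The increments of $f+g$ and of $f-g$ are nonnegative for $j\leq N/2$ and nonpositive for $j>N/2$. That of $f+g$ at $j=1$, and that of $f-g$ at $j=2$, are equal to $2h$. By Lemma~\ref{lem-rado}, neither $\psi_f+\psi_g$ nor $\psi_f-\psi_g$ vanishes in $\C_+$. Therefore $\mu$ has no zero in $\C_+$.

\smallskip
\emph{Step 2: the choice of $s$.} By Proposition~\ref{prop-min}, the function $M(s)=\min_tW_s(t)$ is well defined on $[0,s_0)$. It is concave, as a minimum of affine functions. Its right derivative $M'_+$ is monotone, hence differentiable almost everywhere. Fix a point $s\in(0,s_0)$ where it is differentiable. Integrating $M'_+$, we find $C>0$ such that
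\[
M(s+\sigma)\geq M(s)+M'_+(s)\,\sigma-C\sigma^2
\]
for all small $\sigma$ of either sign.

Let $t$ minimize $W_s$. For every configuration $t'$ and all small $\sigma$,
\[
W_s(t')+\sigma V(t')\geq M(s+\sigma)\geq W_s(t)+M'_+(s)\,\sigma-C\sigma^2.
\]
Taking $t'=t$ shows that $M'_+(s)=V(t)$. For $t'$ near $t$ we may then take $\sigma=-(V(t')-V(t))/(2C)$, and we obtain
\begin{equation}\label{eq-growth}
W_s(t')-W_s(t)\geq\frac{\big(V(t')-V(t)\big)^2}{4C}.
\end{equation}

\smallskip
\emph{Step 3: conclusion.} By Proposition~\ref{prop-S}, the map $X_t$ is a generalized stationary disk satisfying~\eqref{S}. Fix $z\in\C_+$, and apply~\eqref{eq-growth} to the deformation $t'=t(\e)$ of~\eqref{eq-def}. Comparing the terms of order two with the help of~\eqref{eq-Q} and~\eqref{eq-V}, we get
\[
Q_z(\e)\geq\frac{\big(\Re(\e\,\mu(z))\big)^2}{4C}\qquad\text{for all }\e\in\C.
\]
Adding the cases $\e=1$ and $\e=i$ yields
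\[
\frac{\Lambda(z)}{2y^2}\geq\frac{|\mu(z)|^2}{4C}>0.
\]
The choice of $s$ did not depend on $z$, so $X_t$ is regular.
\end{proof}

\section{The passage to the limit}\label{sec5}

\subsection{Approximation by polygons}

\begin{lemma}\label{lem-smooth}
Every acausal Jordan curve $\gamma:\R/\Z\to\R^{3,m}$ is a uniform limit of smooth acausal Jordan curves $\gamma_k$ with $\ps{\dot\gamma_k}{\dot\gamma_k}>0$.
\end{lemma}

\begin{proof}
By acausality, $\gamma=(\beta,T\circ\beta)$, where $\beta$ is a Jordan curve in $\R^3$ and $T$ is a $1$-Lipschitz map from its image to $\R^m$. By Kirszbraun's theorem, $T$ extends to a $1$-Lipschitz map on $\R^3$. Mollifying it and multiplying by $1-1/k$, we obtain smooth $(1-1/k)$-Lipschitz maps $T_k$ that converge to $T$ locally uniformly. By general position, $\beta$ is a uniform limit of smooth embeddings $\beta_k$ of the circle in $\R^3$. We take $\gamma_k=(\beta_k,T_k\circ\beta_k)$.
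\end{proof}

\begin{lemma}\label{lem-equi}
Let $c$ be a smooth acausal Jordan curve with $\ps{\dot c}{\dot c}>0$. For every large even $N$, one can inscribe in $c$ an equilateral $N$-gon with long diagonals, whose vertices are in cyclic order and start at a given point. The mesh of the subdivision and the edge length $h$ tend to $0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Parametrize $c$ by arc length on $\R/L\Z$, starting at the given point. Then $d(c(\sigma),c(\sigma+u))=u^2\rho(\sigma,u)$, where $\rho$ is smooth and $\rho(\sigma,0)=1$. By the implicit function theorem, for small $h$ the equation $u\sqrt{\rho(\sigma,u)}=h$ has a smooth solution $u(\sigma,h)=h+O(h^2)$, uniformly in $\sigma$.

Define $\sigma_0=0$ and $\sigma_{j+1}=\sigma_j+u(\sigma_j,h)$. For $h\in[L/(2N),2L/N]$, the number $\sigma_N=Nh+O(1/N)$ depends continuously on $h$. So for large $N$ some such $h$ gives $\sigma_N=L$. The points $b_j=c(\sigma_j)$ then satisfy $d(b_{j-1},b_j)=h^2$.

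Fix $\delta>0$ such that $\rho\geq1/2$ for $|u|\leq\delta$. Let $\{i,j\}$ be a diagonal, and let $u$ be the length of the shorter arc between $b_i$ and $b_j$. Then $u\geq2h-O(h^2)$. If $u\leq\delta$, we have $d(b_i,b_j)\geq u^2/2>h^2$ for large $N$. If $u\geq\delta$, then by acausality and compactness $d(b_i,b_j)$ exceeds a positive constant independent of $N$, which is larger than $h^2$ for large $N$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm1} and~\ref{thm2}}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Take the curves $\gamma_k$ of Lemma~\ref{lem-smooth}. By Lemma~\ref{lem-equi}, inscribe in $\gamma_k$ an equilateral polygon with long diagonals, with vertices $\gamma_k(\theta_j)$, where $0=\theta_0<\theta_1<\dots<\theta_N=1$. We choose $N=N_k$ so large that $h$ and all the differences $\theta_j-\theta_{j-1}$ are less than $1/k$. Then we choose $s$ as in Proposition~\ref{prop-main}, so small that $\sqrt s\,f_j<1/k$ for all $j$.

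We obtain regular disks $X_k:\C_+\to\R^{3,m+2}$ satisfying~\eqref{S}. The map $X_k$ is the Poisson integral of a step function. Its last two coordinates are bounded by $1/k$, and the others have boundary values $\gamma_k\circ\varphi_k$, where $\varphi_k=\theta_j$ on $[t_j,t_{j+1})$.

\smallskip
\emph{Convergence.} Identify $\overline\R$ with $\R/\Z$ by $\vartheta\mapsto-\cot\pi\vartheta$. Choose three indices $j$ for which $\theta_j$ is nearest to $0$, $1/3$ and $2/3$. After composing $X_k$ with an automorphism of $\C_+$, the three corresponding points $t_j$ lie at $\vartheta=0$, $1/3$ and $2/3$. Then $\varphi_k$ lifts to a nondecreasing function on $\R$ such that
\[
\varphi_k(\vartheta+1)=\varphi_k(\vartheta)+1,\qquad\varphi_k(l/3)\longrightarrow l/3\quad(l\in\Z).
\]
By Helly's theorem, a subsequence converges pointwise to a nondecreasing function $\varphi$ with $\varphi(\vartheta+1)=\varphi(\vartheta)+1$ and $\varphi(l/3)=l/3$. By dominated convergence, $X_k$ converges locally uniformly to $(X,0,0)$, where $X$ is the Poisson integral of $U=\gamma\circ\varphi$. By Proposition~\ref{prop-limit}, the map $X$ is a generalized stationary disk in $\R^{3,m}$ satisfying~\eqref{S}, and it is regular unless $\Lambda\equiv0$.

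\smallskip
\emph{The function $\varphi$ is continuous.} Suppose that it has a jump. By the normalization, the size of the jump is at most $2/3$. So the one-sided limits of $U$ at that point are two distinct points of the curve, and their difference $v$ satisfies $\ps{v}{v}>0$. Move the point to $x=0$ by an automorphism of $\C_+$. As $r\to0^+$, the maps $X(rz)$ converge locally uniformly to
\[
U(0^+)-\frac v\pi\arg z,
\]
whose Weierstrass data is $v/z$. The relation $\ps{\Phi}{\Phi}=0$ passes to the limit and gives $\ps{v}{v}=0$, a contradiction. Thus $\varphi$ is continuous. Hence $X$ extends continuously to $\overline\R$ with boundary values $U$, which proves (i).

\smallskip
\emph{The limit is not degenerate.} Suppose that $\Lambda\equiv0$. Fix $z_0\in\C_+$, and let $\omega$ be the harmonic measure of $\overline\R$ seen from $z_0$. The Laplacian of $z\mapsto d(X(z),X(z_0))$ is a constant multiple of $\Lambda$. So this function is harmonic, and it vanishes at $z_0$. Since $X(z_0)=\int U\dd\omega$, we obtain
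\[
0=\int d\big(U(x),X(z_0)\big)\,\dd\omega(x)=\frac12\iint d\big(U(x),U(x')\big)\,\dd\omega(x)\,\dd\omega(x').
\]
The last integrand is continuous. By acausality it is nonnegative, and positive wherever $U(x)\neq U(x')$. As $U$ is not constant, this is a contradiction.

Therefore $X$ is regular, which is (ii). Assertion (iii) follows from Lemma~\ref{lem-gauss}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Take $X$ and $\varphi$ from Theorem~\ref{thm2}, with $m=1$. The map $\varphi$ might be constant on some arcs, so we change the parametrization. We use the Rad\'o--Kneser--Choquet theorem in the following form~\cite[Chapter~3]{Duren}: the harmonic extension of a continuous, weakly monotone map of degree one onto the unit circle is a diffeomorphism onto the open unit disk $\mathbb D$. Let $H:\C_+\cup\overline\R\to\overline{\mathbb D}$ be the harmonic extension of $e^{2\pi i\varphi}$. Then $X\circ H^{-1}$ is a real-analytic stationary immersion of $\mathbb D$.

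Let $w_k\in\mathbb D$ tend to $e^{2\pi i\theta}$. Every accumulation point $x$ of $H^{-1}(w_k)$ lies in $\overline\R$ and satisfies $\varphi(x)=\theta$, so that $X(x)=\gamma(\theta)$. Hence $X\circ H^{-1}$ extends continuously to $\overline{\mathbb D}$, with boundary values $e^{2\pi i\theta}\mapsto\gamma(\theta)$.
\end{proof}

\begin{rem}\label{rem-eight}
For small $\eta>0$, the curve $\theta\mapsto(\sin2\theta,\sin\theta,0,\eta\cos\theta)$ is a smooth Jordan curve in $\Mink^4$ with spacelike tangents. It bounds no immersed stationary disk. Indeed, the coordinate $X_3$ of such a disk would be harmonic for the induced metric and zero on the boundary, hence zero. The disk would be spacelike in $\Mink^3$, so its projection to the $(X_1,X_2)$-plane would be a local diffeomorphism. The winding numbers of the projected boundary could then not take both signs. But this projection is a figure eight.
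\end{rem}

\end{document}
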